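\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\renewcommand{\O}{\mathcal O}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Bs}{\mathbf B}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Extension of pluricanonical forms from a non-K\"ahler fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

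\begin{document}
\maketitle

\section{Introduction}

\noindent Let $p:\cX\to\DD$ be a proper holomorphic submersion onto the unit disk, with connected fibers $X_t$ of dimension $n$. Our only assumption on the central fiber $X:=X_0$ is that it is of general type. It is then Moishezon, but it need not be K\"ahler, and nothing is assumed about the other fibers.

\begin{quest}\label{Q}
Does every pluricanonical form on $X$ extend to $\cX$? In particular, are the fibers $X_t$ of general type?
\end{quest}

\noindent The Moishezon property is not open, by the examples of Campana \cite{Cam} and LeBrun--Poon \cite{LP}. A positive answer must therefore use something specific to the canonical bundle.

This article does not settle Question \ref{Q} in general. We answer it in every dimension when the map from $X$ to its canonical model contracts no divisor, and for a larger class of threefolds which contains all the spin ones.
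\medskip

\noindent We call a line bundle \emph{nef} if its degree on every compact curve is non-negative. We call it \emph{ample in codimension one} if the sections of some positive multiple define an embedding outside an analytic set of codimension at least two. Our main result is a vanishing theorem for adjoint bundles which may be negative on curves.

\begin{thm}\label{MT}
Let $X$ be a compact connected complex manifold, $L$ a nef line bundle on $X$ and $m\geq2$ an integer. If $mK_X+L$ is ample in codimension one, then
\[
H^1(X,mK_X+L)=0.
\]
\end{thm}

\noindent No multiplier ideal appears in this statement. The obstructions to infinitesimal extension studied by Levine \cite{Lev} and Cao--P\u aun \cite{CP} belong to $H^1(X,mK_X)$. In \cite{CP} they are shown to vanish when $X$ is K\"ahler and they satisfy an $L^2$ condition. In the setting of Theorem \ref{MT} neither hypothesis is needed.

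\begin{cor}\label{C1}
Assume that $K_X$ is ample in codimension one. This is the case if $X$ is of general type and $b_2(X)=1$.
\begin{enumerate}
\item[(a)] Let $p:\cX\to(S,0)$ be a deformation of $X$ over a possibly non-reduced germ of complex space. For each $m\geq2$ the sheaf $p_*\O(mK_{\cX/S})$ is free and commutes with base change.
\item[(b)] For any family $p:\cX\to\DD$ as above, all the fibers are of general type, their plurigenera are independent of $t$, and every pluricanonical form on $X$ extends to $\cX$.
\end{enumerate}
\end{cor}

\noindent There are non-projective Moishezon manifolds of Picard number one whose canonical bundle is big but not nef, cf.\ Bonavero \cite{Bon}. The Kawamata--Viehweg theorem does not apply to them, whereas Theorem \ref{MT} does.
\medskip

\noindent Consider next an arbitrary $X$ of general type, and let $f:X\dashrightarrow Y$ be the map to its canonical model. We say that a prime divisor $E\subset X$ is \emph{critical} if its image in $Y$ has codimension two and its multiplicity in the fixed part of $|kK_X|$ is exactly $k$ for all sufficiently divisible $k$.

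\begin{thm}\label{T2}
Let $X$ be a compact complex manifold of general type.
\begin{enumerate}
\item[(a)] If $c_1(X)$ is divisible in $H^2(X,\Z)$ by an integer $r\geq2$, for instance if $X$ is spin, then $X$ has no critical divisor.
\item[(b)] Assume that $X$ has no critical divisor. Then there are an algebraic set $\Sigma\subset Y$ of codimension at least three and a Zariski open set $X^\circ\subset X$ such that $f:X^\circ\to Y\setminus\Sigma$ is a crepant resolution. Every deformation $X_A$ of $X$ over a local Artinian $\CC$-algebra $A$ induces a flat deformation $Y_A$ of $Y$ and a morphism $X_A^\circ\to Y_A$ extending $f$.
\end{enumerate}
\end{thm}

\begin{cor}\label{C2}
The conclusions of Corollary \ref{C1}{\rm(b)} hold for every threefold $X$ of general type without critical divisors. In particular they hold for all spin threefolds of general type.
\end{cor}

\noindent For $n\geq4$, Theorem \ref{T2} by itself does not give the invariance of plurigenera. We do not control the poles of the extended forms along the divisors contained in $X\setminus X^\circ$.
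\medskip

\noindent Let us compare these statements with earlier work. The invariance of plurigenera for projective families is due to Siu \cite{Siu98,Siu02}. His conjecture for K\"ahler families was recently proved by Li--P\u aun--Wang--Zhou \cite{LPWZ} when the total space is K\"ahler, and by Hu--Liu \cite{HL} when the fibers are. The two results closest to Question \ref{Q} are the following.

\begin{thm}[Rao--Tsai \cite{RT}]\label{RT}
If all the fibers of the smooth proper family $p:\cX\to\DD$ are Moishezon, then their plurigenera are independent of $t$.
\end{thm}

\begin{thm}[Koll\'ar \cite{Kol}]\label{Kol}
Consider a flat proper family of complex spaces whose central fiber is projective, of general type, and has canonical singularities. Then the nearby fibers are projective and have the same plurigenera.
\end{thm}

\noindent In Theorem \ref{RT} the meromorphic functions on the nearby fibers are given in advance. In \cite{Kol} and \cite{HL} one runs a minimal model program on the central fiber and deforms its steps, which requires an ample or K\"ahler class on $X$. Here we compare $X$ directly with its canonical model.

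The main point of the proof is an inequality between discrepancies. Blowing up a smooth point of codimension two of $Y$ creates a divisor of discrepancy one. An exceptional divisor over the manifold $X$ has discrepancy at least one, and discrepancies increase strictly from $X$ to $Y$ over the base locus. We deduce that the image of the base locus in $Y$ has codimension at least three, so it is invisible to $H^1$. This use of codimension two points is borrowed from Shokurov's work on the termination of flips \cite{Sho}. The use of depth three in deformation theory goes back to Schlessinger \cite{Schl}.
\medskip

\noindent In the last part of the article we answer a question raised in \cite{CP}. There, the equation $\dbar u=D'v$ is solved with $L^2$ estimates relative to a smooth K\"ahler metric, under the additional hypothesis that $v$ is $L^2$ for some complete metric on the complement of the singular set of the weight. The authors ask whether this hypothesis can be removed. It cannot.

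\begin{thm}\label{T3}
There exist a projective surface $X$, a line bundle $(L,e^{-\varphi})$ with semi-positive curvature and analytic singularities along a smooth curve $Z$, and a bounded $L$-valued $(1,1)$-form $v$, smooth on $X\setminus Z$, with the following properties. The form $D'v$ is smooth and $\dbar$-closed on $X$. Both $v$ and $D'v$ are $L^2$ with respect to $e^{-\varphi}$ and any K\"ahler metric on $X$. The equation $\dbar u=D'v$ has no solution.
\end{thm}

\tableofcontents

\section{The ample model of an adjoint bundle}\label{prelim}

\subsection{Two standard results}
The first one is the extension theorem of Scheja \cite{Sch}.

\begin{thm}\label{scheja}
Let $\cF$ be a coherent sheaf on a complex space $T$, and let $A\subset T$ be a closed analytic set. Assume that $\operatorname{depth}\cF_x\geq\dim_xA+c$ for every $x\in A$. Then $H^i(T,\cF)\to H^i(T\setminus A,\cF)$ is bijective for $i\leq c-2$ and injective for $i=c-1$.
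\end{thm}

\noindent For the second one we refer to \cite[5.22, 5.25]{KM98} and \cite[1-2-5]{KMM}.

\begin{thm}\label{klt}
Let $(Y,\Delta)$ be a projective klt pair and let $D$ be a $\Q$-Cartier integral Weil divisor. Then $Y$ has rational singularities and $\O_Y(D)$ is Cohen--Macaulay. If $D-(K_Y+\Delta)$ is ample, then $H^i(Y,\O_Y(D))=0$ for $i>0$.
\end{thm}

\subsection{Construction and notations}\label{cons}
Let $X$ be a compact connected complex manifold of dimension $n$, let $L$ be nef and let $m\geq2$. We assume that $D:=mK_X+L$ is big. By Moishezon's theorem there is a modification $\pi:W\to X$ with $W$ smooth and projective. We set
\[
M:=\tfrac1m\pi^*L,\qquad R:=K_W-\pi^*K_X .
\]
The class $M$ is nef. Since $X$ is smooth, $R$ is an effective integral divisor whose components are exactly the $\pi$-exceptional divisors.

The class $K_W+M=\frac1m\pi^*D+R$ is big, so it is $\Q$-linearly equivalent to $H+E$ with $H$ ample and $E\geq0$. For a small rational $\ep\in(0,1)$, let $\Delta$ be the sum of $\ep E$ and a general effective $\Q$-divisor in the ample class $M+\ep H$. Then $(W,\Delta)$ is klt and $K_W+\Delta\sim_\Q(1+\ep)(K_W+M)$. By \cite{BCHM} this pair has a canonical model $\rho:W\dashrightarrow Y$. Here $\rho$ is a birational contraction, $(Y,\Delta_Y)$ is klt and $K_Y+\Delta_Y$ is ample.

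We keep $(Y,\Delta_Y)$, and we replace $W$ by a higher smooth model on which $\rho$ is a morphism. The integral Weil divisor $D_Y:=\rho_*(mK_W+\pi^*L)$ is $\Q$-Cartier and ample, and
\begin{equation}\label{ample}
D_Y-(K_Y+\Delta_Y)\sim_\Q\Big(1-\frac{1+\ep}{m}\Big)D_Y .
\end{equation}
We have $K_W+M=\frac1m\rho^*D_Y+G$, where $G$ is effective and $\rho$-exceptional. For sufficiently divisible $k$, the fixed part of $|k\pi^*D+kmR|$ is $kmG$. It contains $kmR$, because $R$ is $\pi$-exceptional. Thus $N:=G-R$ is effective, both $N$ and $R$ are $\rho$-exceptional, and
\begin{equation}\label{system}
\pi^*|kD|=\rho^*|kD_Y|+kmN .
\end{equation}
Let $\Bs\subset X$ be the stable base locus of $D$ and let $f:=\rho\circ\pi^{-1}$. By \eqref{system},
\begin{equation}\label{base}
\pi^{-1}(\Bs)=\Supp N,\qquad f\ \text{is holomorphic on }X\setminus\Bs .
\end{equation}
Finally we define
\[
\Sigma:=\rho(\Supp N),\qquad Y^\circ:=Y\setminus\Sigma,\qquad
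X^\circ:=\{x\in X\setminus\Bs:\ f(x)\in Y^\circ\}.
\]
It follows from \eqref{base} that $\pi^{-1}(X^\circ)=\rho^{-1}(Y^\circ)$. Hence $X^\circ$ is Zariski open and $f:X^\circ\to Y^\circ$ is a proper bimeromorphic morphism.

When we study the canonical bundle we take $L=0$. Then $Y$ is the canonical model of $X$ and $\pi^*K_X=\rho^*K_Y+N$.

\subsection{Points of codimension two}\label{two}
Let $B\subset Y$ be an irreducible subvariety of codimension two, with generic point $\eta$. Put $S:=\Spec\O_{Y,\eta}$ and $W_\eta:=W\times_YS$. Then $W_\eta\to S$ is a resolution of a normal excellent surface. Its exceptional curves correspond to the prime divisors $F\subset W$ with $\rho(F)=B$.

For such a divisor, let $R_F$ and $N_F$ be its coefficients in $R$ and $N$, and let $a_F$ be its discrepancy over $S$. The latter is defined because rational surface singularities are $\Q$-factorial. Since $M$ is nef, the negativity lemma gives $\rho^*\rho_*M-M\geq0$ on $W_\eta$. Therefore
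\begin{equation}\label{disc}
a_F\geq R_F+N_F\geq0,\qquad\text{and}\quad a_F=R_F+N_F\ \text{ if }L=0 .
\end{equation}

Let $\widetilde S\to S$ be the minimal resolution. Its exceptional curves have non-positive discrepancy, hence discrepancy zero by \eqref{disc}. So $a_F$ is also the discrepancy of $F$ over the regular surface $\widetilde S$. The morphism $W_\eta\to\widetilde S$ is a sequence of blow-ups of closed points, and we obtain the following.
\begin{enumerate}
\item[(i)] If $F$ is not exceptional over $\widetilde S$, then $a_F=R_F=N_F=0$.
\item[(ii)] If $F$ is exceptional over $\widetilde S$, then $a_F\geq1$. Equality holds exactly when $F$ is the divisor $F_\xi$ obtained by blowing up a closed point $\xi\in\widetilde S$.
\item[(iii)] If the fiber $\Phi_\xi$ of $W_\eta$ over a closed point $\xi\in\widetilde S$ is not a point, it is a connected union of curves, one of which is $F_\xi$.
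\end{enumerate}

\section{Proof of Theorem \ref{MT} and Corollary \ref{C1}}

\noindent We keep the notations of Section \ref{prelim}. The first step is a bound on the dimension of $\Sigma$. In the second one we transfer the cohomology from $X$ to $Y$.

\subsection{The image of the base locus}

\begin{lemme}\label{avoid}
Let $F\subset W$ be a $\pi$-exceptional prime divisor such that $B:=\rho(F)$ has codimension two. If $N_F=0$, then $\rho(F\cap\Supp N)\neq B$.
\end{lemme}

\begin{proof}
Since $N_F=0$, the set $F\cap\Supp N$ has dimension at most $n-2$. Hence for general $y\in B$ the fiber $F_y:=F\cap\rho^{-1}(y)$ is a union of compact curves, none of which is contained in $\Supp N$.

The set $Z:=\pi(F)\setminus\Bs$ has dimension at most $n-2=\dim B$, and $f$ maps it holomorphically to $B$. The fibers of $f|_Z$ are therefore discrete, except over a subset of measure zero of $B$. Fix a general point $y$ outside this subset, and let $C$ be a component of $F_y$.

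By \eqref{base}, $\pi$ maps the non-empty connected set $C\setminus\Supp N$ into the discrete set $Z\cap f^{-1}(y)$. Thus $\pi(C)$ is a single point, which does not belong to $\Bs$. Using \eqref{base} again, we get $C\cap\Supp N=\emptyset$. This holds for each component $C$, so $y\notin\rho(F\cap\Supp N)$.
\end{proof}

\begin{proposition}\label{three}
The set $\Sigma$ has codimension at least three in $Y$ in each of the following cases:
\begin{enumerate}
\item[(a)] the map $f$ contracts no divisor of $X$;
\item[(b)] $L=0$ and $X$ has no critical divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
The divisor $N$ is $\rho$-exceptional, so $\Sigma$ has codimension at least two. Suppose that a component of $N$ maps onto a subvariety $B$ of codimension two. We use the notations of Subsection \ref{two}. By (i), this component is a curve in one of the fibers $\Phi_\xi$.

We claim first that $N_{F_\xi}=0$. By \eqref{disc} and (ii) we have $R_{F_\xi}+N_{F_\xi}\leq1$. Since $R_{F_\xi}$ is an integer, it is enough to exclude $R_{F_\xi}=0$. In that event $\pi(F_\xi)$ would be a divisor of $X$ contracted onto $B$. This is impossible in case (a). In case (b) we would have $N_{F_\xi}=1$ by \eqref{disc}, so this divisor would be critical. The claim follows.

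Next, every component $F$ of $\Phi_\xi$ with $N_F=0$ is $\pi$-exceptional. In case (a) this is the hypothesis. In case (b) we have $R_F=a_F\geq1$.

By Lemma \ref{avoid}, a component of $\Phi_\xi$ with $N_F=0$ does not meet $\Supp N$ in $W_\eta$. All the components adjacent to it thus have coefficient zero in $N$ as well. Since $\Phi_\xi$ is connected and contains $F_\xi$, none of its components belongs to $N$. This contradicts the choice of $\xi$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{MT}]
Since $D=mK_X+L$ is ample in codimension one, it is big and $f$ contracts no divisor. By Proposition \ref{three} we have $\dim\Sigma\leq n-3$.

Let $\Sigma'$ be the union of $\Sigma$ with the indeterminacy set of $f^{-1}$. As $Y$ is normal, $\Sigma'\cap Y^\circ$ is the set over which the proper morphism $f:X^\circ\to Y^\circ$ has positive-dimensional fibers. The union of these fibers has dimension at most $n-2$. Consequently
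\[
\dim\Sigma'\leq n-3 .
\]
Put $V:=Y\setminus\Sigma'$ and $U:=X^\circ\cap f^{-1}(V)$. The map $f:U\to V$ is an isomorphism, and it identifies $\O_U(D)$ with $\O_V(D_Y)$. The set $X\setminus U=\pi(\rho^{-1}(\Sigma'))$ is analytic. It has codimension at least two, since any divisor contained in it would be contracted by $f$.

Theorem \ref{scheja} on $X$, with $c=2$, gives an injection
\[
H^1(X,D)\hookrightarrow H^1(U,D)=H^1(V,\O_Y(D_Y)).
\]
The sheaf $\O_Y(D_Y)$ is Cohen--Macaulay by Theorem \ref{klt}. So Theorem \ref{scheja} applies on $Y$ with $c=3$, and
\[
H^1(V,\O_Y(D_Y))=H^1(Y,\O_Y(D_Y)).
\]
The last group is zero by \eqref{ample} and Theorem \ref{klt}.
\end{proof}

\begin{remark}
The smoothness of $X$ was only used through three facts: $X$ is normal, $K_X$ is Cartier, and every exceptional divisor over $X$ has discrepancy at least one. Hence Theorem \ref{MT} remains true if $X$ has Gorenstein terminal singularities.

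Some hypothesis on the contracted divisors is necessary. If $X$ is the blow-up of a point on a canonically polarized surface, then $H^1(X,2K_X)\neq0$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{C1}]
Assume first that $X$ is of general type with $b_2(X)=1$, and that $f$ contracts a prime divisor $E$. Then $\pi^*E$ is $\rho$-exceptional, so that
\[
(\rho^*K_Y)^{n-1}\cdot\pi^*E=0,\qquad(\rho^*K_Y)^{n-1}\cdot\pi^*K_X=K_Y^n>0 .
\]
The class of $E$ is a rational multiple of that of $K_X$, so it must be zero. This is absurd, because $\pi^*E$ is a non-zero effective divisor on a projective manifold. Thus $f$ contracts no divisor. In particular $\Bs$ contains no divisor, and $K_X$ is ample in codimension one. The same argument works whenever the Picard number of $X$ is one.

(a) By Theorem \ref{MT} we have $H^1(X,mK_X)=0$ for $m\geq2$. The statement then follows from the theorem on cohomology and base change.

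(b) By (a), for each $m\geq2$ the number $h^0(X,mK_X)$ is the generic value of $h^0(X_t,mK_{X_t})$ on $\DD$. By upper semicontinuity, $h^0(X_t,mK_{X_t})\geq h^0(X,mK_X)$ for all $t$ and all $m\geq2$. Hence every fiber is of general type, and in particular Moishezon. Theorem \ref{RT} shows that all the plurigenera are constant on $\DD$. By Grauert's theorem the direct images commute with base change, and since $\DD$ is Stein the forms on $X$ extend to $\cX$.
\end{proof}

\section{More results and applications}

\noindent In the next three subsections $X$ is of general type and $L=0$.

\subsection{A topological condition}
We prove here Theorem \ref{T2}(a). Write $c_1(K_X)=r\gamma$ with $\gamma\in H^2(X,\Z)$. The image of $\gamma$ in the vector space $H^2(X,\O_X)$ is torsion, hence zero, so $\gamma$ is the class of a line bundle. The group of line bundles with trivial first Chern class is divisible. Therefore $K_X\simeq\Lambda^{\otimes r}$ for some line bundle $\Lambda$.

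As $X$ is Moishezon, $\Lambda$ has a non-zero meromorphic section. Its $r$-th power is a meromorphic $n$-form $\Omega$ such that
\begin{equation}\label{order}
\ord_E\Omega\equiv0\pmod r\qquad\text{for every prime divisor }E\subset X .
\end{equation}

Suppose that $X$ has a critical divisor, with strict transform $F\subset W$ and image $B\subset Y$. Then $R_F=0$ and $N_F=1$, so $a_F=1$. By (ii) of Subsection \ref{two} we have $F=F_\xi$ for some closed point $\xi\in\widetilde S$.

The ring $\O_{\widetilde S,\xi}$ is regular and essentially of finite type over $\CC$. Write $\Omega=g\,\Omega_0$, where $\Omega_0$ generates its module of $n$-forms. Each prime divisor of $\widetilde S$ through $\xi$ is either the transform of a divisor of $Y$ or one of the curves in (i). In both cases its coefficient in $R$ is zero, so it is a divisor on $X$.

By \eqref{order} and the factoriality of $\O_{\widetilde S,\xi}$, we get $g=uh^r$ with $u$ a unit and $h$ a rational function. It follows that
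\[
\ord_F\Omega=r\ord_Fh+1 .
\]
This contradicts \eqref{order}, since $F$ is a divisor on $X$. \qed

\subsection{Deformation of the canonical model}
We prove next Theorem \ref{T2}(b). By Proposition \ref{three}, $\Sigma$ has codimension at least three. The resolution $f:X^\circ\to Y^\circ$ is crepant because $N=0$ over $Y^\circ$.

Let $j:Y^\circ\to Y$ be the inclusion and put $g:=j\circ f$. The variety $Y$ has rational singularities, so $f_*\O_{X^\circ}=\O_{Y^\circ}$ and $R^1f_*\O_{X^\circ}=0$. It is also Cohen--Macaulay, so Theorem \ref{scheja} on Stein open sets gives $j_*\O_{Y^\circ}=\O_Y$ and $R^1j_*\O_{Y^\circ}=0$. By the Leray spectral sequence,
\begin{equation}\label{push}
g_*\O_{X^\circ}=\O_Y,\qquad R^1g_*\O_{X^\circ}=0 .
\end{equation}

Let $X_A^\circ$ be the open subspace of $X_A$ supported on $X^\circ$, and define $\mathcal A:=g_*\O_{X_A^\circ}$. By flatness, \eqref{push} and induction on the length, we have $R^1g_*(\O_{X_A^\circ}\otimes_AQ)=0$ for every finite $A$-module $Q$. The functor
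\[
Q\longmapsto g_*(\O_{X_A^\circ}\otimes_AQ)
\]
is therefore exact. A finite presentation of $Q$ identifies it with $Q\mapsto\mathcal A\otimes_AQ$. Hence $\mathcal A$ is flat over $A$ and $\mathcal A\otimes_A\CC=\O_Y$.

It remains to see that $Y_A:=(Y,\mathcal A)$ is a complex space. The coordinates of a local embedding of $Y$ in $\CC^e$ lift locally to sections of $\mathcal A$, that is, to holomorphic functions on an open subspace of $X_A^\circ$. These functions define a homomorphism $\O_{\CC^e}\otimes A\to\mathcal A$. It is surjective modulo the nilpotent maximal ideal of $A$, hence surjective. Its kernel is coherent, since $\mathcal A$ has a finite filtration whose quotients are isomorphic to $\O_Y$. The morphism $X_A^\circ\to Y_A$ is given by the definition of $\mathcal A$. \qed

\subsection{Threefolds}

\begin{proof}[Proof of Corollary \ref{C2}]
By Proposition \ref{three} the set $\Sigma$ is finite. For $x\in\Bs$, the connected set $\pi^{-1}(x)$ is contained in $\Supp N$, so $\rho$ maps it to a point. Thus $\rho$ is constant on every fiber of $\pi$, and $f:X\to Y$ is holomorphic.

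We have $f_*\O_X=\O_Y$ and $R^1f_*\O_X=0$. Under these two conditions $f$ extends, over a smaller disk, to a morphism $\cX\to\cY$ with $\cY$ a flat deformation of $Y$, cf.\ \cite[11.4]{KM92}. This morphism is a local isomorphism near a general point of $X$. So for small $t$ the map $X_t\to Y_t$ is generically finite, and $Y_t$ is projective by Theorem \ref{Kol}. Hence $X_t$ is Moishezon.

By Theorem \ref{RT} the plurigenera are constant on the smaller disk. We conclude as in the proof of Corollary \ref{C1}(b). The assertion on spin threefolds follows from Theorem \ref{T2}(a).
\end{proof}

\subsection{On the equation $\dbar u=D'v$}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $P\in H^0(\PP^1,\O(4))$ have four simple zeros. The weight $\varphi:=\log|P|$ defines a metric $e^{-\varphi}$ on $\O(2)$, with analytic singularities and semi-positive curvature. The function $e^{-\varphi}$ is locally integrable. Let $\sigma$ be a nowhere vanishing section of $K_{\PP^1}+\O(2)$.

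The form $Pe^{-\varphi}\bar\sigma$ is a bounded $(0,1)$-form with values in $\O(2)$, smooth outside the zeros of $P$. Since $H^1(\PP^1,\O(2))=0$, there is a section $h$ of $\O(2)$ such that
\[
\dbar h=Pe^{-\varphi}\bar\sigma .
\]
By elliptic regularity, $h$ is continuous, and it is smooth outside the zeros of $P$. We define
\[
g:=e^{\varphi}\,\overline{h/P}.
\]
This is a bounded section of $\O(2)$, and outside the zeros of $P$ we have
\[
D'g=e^{\varphi}\partial(e^{-\varphi}g)=e^{\varphi}\,\overline{\dbar(h/P)}=\sigma .
\]

Let $T$ be an elliptic curve with flat coordinate $w$. We take $X:=\PP^1\times T$ and $Z:=(P=0)\times T$, and we let $(L,e^{-\varphi})$ be the inverse image of $(\O(2),e^{-\varphi})$. The form
\[
v:=g\,dw\wedge d\bar w
\]
is bounded, hence $L^2$ with respect to $e^{-\varphi}$. Moreover $D'v=\sigma\wedge dw\wedge d\bar w$ is smooth, $\dbar$-closed and $L^2$.

Under the trivialization of $K_X+L$ given by $\sigma\wedge dw$, the form $D'v$ corresponds to $\pm d\bar w$. A solution of $\dbar u=D'v$, even as a current on $X\setminus Z$, would give a distribution $\psi$ with $\partial\psi/\partial\bar w=1$. Pairing this equation with a test function pulled back from $\PP^1\setminus(P=0)$, of non-zero integral, gives a contradiction.
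\end{proof}

\end{document}
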